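\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\ONE}{\mathbf 1}
\DeclareMathOperator{\irr}{irr}

\title{Perfectly packing graphs with bounded degeneracy and irregular degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that graphs of bounded degeneracy and maximum degree at most $cn/\log n$ pack perfectly into any dense $n$-vertex quasirandom graph with the right number of edges, under two conditions on degrees alone: the graphs must be far from regular on average, and must satisfy a divisibility condition. Neither leaves nor bare paths are required, and all the graphs may be spanning. In particular, Wilson's decomposition theorem holds for such graphs on up to $cn$ vertices.
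\end{abstract}

\maketitle

\section{Introduction}

A family $(G_s)_{s\in[s^*]}$ of \emph{guests} \emph{packs} into a \emph{host} $H$ if $H$ contains edge-disjoint copies of all the guests. The packing is \emph{perfect} if these copies use every edge of $H$.

For copies of one fixed guest, Wilson~\cite{Wilson} proved that divisibility is the only obstruction to perfectly packing a large complete graph. Keevash~\cite{Keevash} and Glock, K\"uhn, Lo and Osthus~\cite{GKLO} proved versions of this for quasirandom hosts and for hypergraphs.

Less is known when the guests grow with the host. After the work of B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT} on trees, Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT} found approximate packings of arbitrary bounded degree guests. Perfect packings are known for bounded degree trees~\cite{JKKO}, for copies of a single tree as in Ringel's conjecture~\cite{MPS,KSRingel}, and for $2$-regular guests~\cite{GJKKO,KSOber,KMO}.

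For general guests with large degrees, Allen, B\"ottcher, Hladk\'y and Piguet~\cite{DegPack} proved an approximate packing theorem, assuming bounded degeneracy and maximum degree at most $cn/\log n$. Two perfect packing theorems build on it. Allen, B\"ottcher, Clemens and Taraz~\cite{ABCT} require $\Omega(n)$ guests that have $\Omega(n)$ leaves and miss $\Omega(n)$ host vertices. These authors, with Hladk\'y and Piguet~\cite{ABCHPT}, showed that bare paths can replace the leaves, if the non-spanning guests also have enough vertices of a fixed odd degree. In~\cite{ABCT} it is suggested that both the demand for leaves and the demand for non-spanning guests can be relaxed. We replace both by conditions on the degree sequences.

\subsection{Main result}

A graph is \emph{$D$-degenerate} if its vertices can be ordered so that each has at most $D$ earlier neighbours. An $n$-vertex graph of density $p$ is \emph{$(\xi,L)$-quasirandom} if each set $S$ of at most $L$ vertices has $(1\pm\xi)p^{|S|}n$ common neighbours. We add isolated vertices to each guest until it has $n$ vertices.

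\begin{definition}[irregularity, fitting]
Let $\irr(G)$ be the number of vertices of $G$ outside a largest set of vertices of equal degree. Define $\irr_q(G)$ in the same way, with degrees taken modulo $q$. The family $(G_s)$ \emph{fits $H$ modulo $q$} if $\deg_H(v)\equiv\sum_s\deg_{G_s}(x_s)\pmod q$ for all $v\in V(H)$ and all choices of $x_s\in V(G_s)$.
\end{definition}

\begin{theorem}[main result]\label{thm:main}
For every $D$ and $\mu,\hat p_0>0$ there are $K,L,n_0$ and $\xi,c>0$ such that the following holds for $n\ge n_0$. Let $H$ be an $n$-vertex $(\xi,L)$-quasirandom graph of density at least $\hat p_0$. Let $(G_s)_{s\in[s^*]}$ be $D$-degenerate $n$-vertex graphs of maximum degree at most $cn/\log n$ with $\sum_se(G_s)=e(H)$. Suppose that
\begin{enumerate}[label=\rm(I\arabic*)]
\item\label{I1} $\sum_s\irr(G_s)\ge\mu n^2$, and
\item\label{I2} for each prime power $q$, either $\sum_s\irr_q(G_s)\ge Kn$ or $(G_s)$ fits $H$ modulo $q$.
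\end{enumerate}
Then $(G_s)$ packs perfectly into $H$.
\end{theorem}

Adding single edges as further guests gives the following.

\begin{corollary}\label{cor:one}
In the setting of Theorem~\ref{thm:main}, with suitable constants, assume only $\sum_se(G_s)\le e(H)$. Then either of the following conditions, in place of \ref{I1} and \ref{I2}, implies that $(G_s)$ packs into $H$.
\begin{enumerate}[label=\rm(\alph*)]
\item For some $j\ge0$, at least $\mu n$ guests each have at least $\mu n$ vertices of degree $j$ and at least $\mu n$ of degree $j+1$.
\item Condition \ref{I1} holds and $\sum_se(G_s)\le e(H)-Kn$.\qed
\end{enumerate}
\end{corollary}

The case $j=0$ of (a) is the main theorem of~\cite{ABCT}, except that our $L$ is larger. The case $j=1$ allows all guests to be spanning trees. Theorem~\ref{thm:main} also extends Wilson's theorem to guests of linear order.

\begin{corollary}\label{cor:wilson}
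For every $D$ and $\hat p_0>0$ there are $L,n_0,\xi,c$ such that the following holds for $n\ge n_0$. Let $H$ be as in Theorem~\ref{thm:main}, and let $G$ be a $D$-degenerate graph with $e(G)>0$, $v(G)\le cn$ and $\Delta(G)\le cn/\log n$. Then $H$ decomposes into copies of $G$ if and only if $e(G)$ divides $e(H)$ and the greatest common divisor of the degrees of $G$ divides every degree of $H$.
\end{corollary}
\begin{proof}
Necessity is clear. Pad $G$ to $n$ vertices and take $e(H)/e(G)$ copies; for small $c$ this number is at least $Kn$. As $\irr(G)\ge e(G)/D$, condition \ref{I1} holds with $\mu=\hat p_0/(3D)$. For each $q$, either $\irr_q(G)\ge1$ or the family fits $H$ modulo $q$.
\end{proof}

Each hypothesis has the right order of magnitude. For the maximum degree this is shown in~\cite{ABCT}. Suppose that guests of bounded degree perfectly pack $H$, and let $k_s$ be the most common degree in $G_s$. Then $\sum_v|\deg_H(v)-\sum_sk_s|=O(\sum_s\irr(G_s))$. A quasirandom host can make the left side $\Omega(\xi n^2)$, so $\mu n^2$ in \ref{I1} cannot be replaced by $o(n^2)$. Similarly, all but $\sum_s\irr_q(G_s)$ host vertices must have the same degree modulo $q$, so $Kn$ in \ref{I2} cannot be replaced by $o(n)$. If $\sum_s\irr_q(G_s)=0$, then fitting modulo $q$ is necessary.

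For small positive $\sum_s\irr_q(G_s)$, degrees no longer decide the question. For example, there is no perfect packing if the guests have just two odd vertices, which are adjacent, and $H$ has just two odd vertices, which are not.

\subsection{Proof outline}

By \ref{I1}, many guests have many vertices of two bounded degrees $d_0<d_1$. From some of these guests we delete an independent set of such vertices, and we embed what remains. Each deleted vertex becomes a \emph{star} whose leaves are fixed and whose centre is still to be chosen. We use the stars to absorb the edges left by an approximate packing of the other guests. Exchanging a star of size $d_0$ for one of size $d_1$ changes a degree by $d=d_1-d_0$. Condition \ref{I2} lets us make all leftover degrees divisible by $d$.

The absorption is iterative, as in~\cite{KKO,BKLO,GKLO}. Each level of stars moves the leftover into a vertex set of half the size, until a bounded absorber can finish. The difficulty is that the leaves of the stars may have degree $cn/\log n$, so that we have little control over the hypergraph of leaf sets. We show that this hypergraph satisfies an $\ell_1$ expansion inequality. This gives a fractional decomposition of any sparse leftover together with a reserved graph. We round it, and cover what remains using Haxell's theorem and short augmenting paths.

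Several ideas come from earlier work. Postponing vertices of low degree is central to~\cite{ABCT,ABCHPT}. Regarding pairs of a guest and a host vertex as extra edges, and correcting fractional weights by signed ones, also occur in~\cite{KSOber,KMO}. Our bounded absorber is modelled on the transformers of~\cite{BKLO}. Our embedding process follows the plan of~\cite{DegPack}. In that process, and in the rounding step, we rescale probabilities to obtain martingales, as Blikstad, Svensson, Vintan and Wajc~\cite{BSVW} do for online matchings.

\subsection{Organisation}

Section~\ref{sec:prelim} contains notation and tools, and Section~\ref{sec:stars} defines star systems. Section~\ref{sec:const} fixes the constants. The main lemmas are stated in Section~\ref{sec:lemmas}, and Theorem~\ref{thm:main} is deduced from them in Section~\ref{sec:main}. They are proved in Sections~\ref{sec:embed}--\ref{sec:level}. Section~\ref{sec:concl} lists what remains open.

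\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $N_G(S)$ for the common neighbourhood of $S$, and $u\times S$ for $\{uz:z\in S\}$. A graph is \emph{$d$-divisible} if all its degrees are multiples of $d$. In an ordered graph, the earlier neighbours of a vertex are its \emph{parents}. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$.

In a process on $m$ vertices, an event is \emph{very likely} if it fails with probability at most $m^{-A}$, where $A$ can be made as large as needed by taking $c$ small and $m$ large. We take union bounds over polynomially many such events without comment.

\subsection{Probabilistic tools}

We use the inequalities of Chernoff (also for hypergeometric variables), Azuma and McDiarmid; see~\cite{JLR}. We also use Freedman's inequality~\cite{Freedman}: a martingale with increments bounded by $R$ and total conditional variance at most $\sigma^2$ moves by $\tau$ with probability at most $2\exp(-\tau^2/(2\sigma^2+2R\tau))$. Its standard forms for nonnegative sums are as follows.

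\begin{lemma}\label{lem:freedman}
Let $Y_1,Y_2,\ldots\in[0,R]$ be revealed in turn, and let $\Lambda$ be the sum of their conditional expectations. For $\lambda,\tau>0$,
\[
\Prob\Big[\Lambda\le\lambda,\ \big|\textstyle\sum Y_i-\Lambda\big|\ge\tau\Big]\le2e^{-\tau^2/(2R(\lambda+\tau))},\qquad
\Prob\Big[\Lambda\le\lambda,\ \sum Y_i\ge\tau\Big]\le(e\lambda/\tau)^{\tau/R}.
\]
\end{lemma}

\begin{lemma}[product lemma]\label{lem:prod}
Consider $N$ products, each of at most $r$ factors with values in $[0,B]$, where $B\ge1$. Each factor is constant or is revealed at a specified step of a random process. Factors of one product are revealed at different steps, and each step reveals at most $\Delta$ factors. Suppose that each factor has a given interval $[a,a']\subseteq[0,B]$ which always contains its conditional expectation. Then the sum of the products lies between $\sum\prod a-\tau$ and $\sum\prod a'+\tau$, except with probability $2\exp(-\tau^2/(2rB^{2r}\Delta N))$.
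\end{lemma}
\begin{proof}
Replacing each unrevealed factor by its $a'$ gives a supermartingale. A step revealing $j$ factors changes it by at most $B^rj$, and $\sum j^2\le r\Delta N$. Apply Azuma's inequality. The lower bound is symmetric.
\end{proof}

\subsection{Degenerate graphs}

\begin{lemma}\label{lem:order}
Let $G$ be $D$-degenerate with $n/2\le v(G)\le n$, and let $Z$ be a set of at most $n/20$ vertices. There is $A\supseteq Z$ with $|A|\le2|Z|$ such that each vertex outside $A$ has at most $2D$ neighbours in $A$. Moreover, $G$ has an order that begins with $A$, gives each vertex at most $4D$ parents, and ends with at least $n/(10D+10)$ independent vertices.
\end{lemma}
\begin{proof}
Starting from $Z$, repeatedly add a vertex with more than $2D$ neighbours in the current set. After $j$ additions $(2D+1)j\le D(|Z|+j)$, so $j\le|Z|$. At least $3n/20$ vertices outside the final set $A$ have degree at most $4D$. As $G$ is $(D+1)$-colourable, enough of them are independent. Put these last, put $A$ first, and otherwise use a $D$-degenerate order.
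\end{proof}

\section{Star systems}\label{sec:stars}

Fix $0\le d_0<d_1$, and put $d=d_1-d_0$ and $r=d_1+1$.

\begin{definition}[star system]
A \emph{star system} $\cS$ on a vertex set $Y$ consists of a set $\Sigma$ of guests, a set $F_s\subseteq Y$ for each $s\in\Sigma$, and a family of \emph{stars}, possibly with repetitions. A star consists of one $s\in\Sigma$ and either $d_0$ or $d_1$ vertices of $Y\setminus F_s$, its \emph{leaves}. It is \emph{short} or \emph{long} accordingly. Each $s$ lies in exactly $|F_s|$ stars. We write $e(\cS)$ for the sum of the numbers of leaves of the stars.

The members of $Y\cup\Sigma$ are \emph{elements}. A pair $us$ with $u\in F_s$ is a \emph{slot}. A \emph{link} is a slot or a pair of vertices. \emph{Placing} a star $S\ni s$ at $u\in F_s$ uses the links $u\times S$. We say that $\cS$ \emph{decomposes} a graph $R$ if its stars can be placed so that each slot and each edge of $R$ is used exactly once, and no other link is used.
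\end{definition}

Star systems arise as follows. Let $I_s$ be an independent set in $G_s$ whose vertices have degree $d_0$ or $d_1$. Call $G_s-I_s$ the \emph{core}, and let $\phi_s$ embed it bijectively onto $V(H)\setminus F_s$. Each $x\in I_s$ gives a star $\{s\}\cup\phi_s(N(x))$. If this system decomposes $R$, then the embeddings of the cores can be completed using exactly the edges of $R$.

The pair $(R,\cS)$ is \emph{balanced} if every vertex $v$ satisfies
\begin{equation}\label{eq:bal}
\deg_R(v)\equiv\#\{\text{stars containing }v\}+d_0\,\#\{\text{slots containing }v\}\pmod d.
\end{equation}
If $\cS$ decomposes $R$, then $(R,\cS)$ is balanced.

\section{Constants}\label{sec:const}

Put $D_1=\lceil40D/\mu\rceil$, $D'=8D+3D_1$ and $L=(D')^2$. We shall have $d_1\le D_1$, and we shall work in graphs of density about $p\ge\hat p_0/9$. A constant is \emph{basic} if it depends only on $D,\mu,\hat p_0$. The symbols $O,\Omega,\Theta$ hide basic constants, and a subscript indicates a further dependence. In Lemmas~\ref{lem:embed} and~\ref{lem:pack} and their proofs, the hidden constants depend on $D'$ and $p_0$ instead. We choose
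\[
\tfrac1n\ll\tfrac1{m_0}\ll c\ll\xi\ll\gamma_1,\tfrac1K\ll\eps_1\ll\nu\ll\gamma_0\ll\eps_0\ll\mu,\hat p_0,\tfrac1D .
\]
An ordered graph is \emph{tame} if it has between $n/2$ and $n$ vertices, maximum degree at most $2cn/\log n$, and at most $D'$ parents at each vertex, and if its last $n/(2D')$ vertices are independent.

\section{Main lemmas}\label{sec:lemmas}

Let $V$ be a set of $n$ vertices. The first lemma extends a partial embedding of one guest.

\begin{lemma}[embedding lemma]\label{lem:embed}
Let $1/n\ll c\ll\alpha\ll p_0,1/D'$ and $p_0\le p\le1$. Let $G$ be tame, let $A$ be an initial segment of $G$, and let $\phi\colon A\to V$ be injective. Let $\Gamma$ be a graph on $V_0\subseteq V\setminus\phi(A)$, where $|V_0|=v(G)-|A|\ge n/2$ and $|A|\le\alpha n$. Put $N(u)=N_\Gamma(u)$ for $u\in V_0$, and let $N(u)\subseteq V_0$ be given for $u\in\phi(A)$. Suppose that
\begin{enumerate}[label=\rm(E\arabic*)]
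\item\label{E1} $|V_0\cap\bigcap_{u\in S}N(u)|=(1\pm\alpha)p^{|S|}|V_0|$ for all $S\subseteq V_0\cup\phi(A)$ with $|S|\le2D'$, and
\item\label{E2} for each $v\in V_0$ and each interval $I$ of $G-A$,
\[\sum_{x\in I}\ \prod_{y\in N_G(x)\cap A}p^{-1}\ONE[v\in N(\phi(y))]=|I|\pm\alpha n.\]
\end{enumerate}
Then a random process very likely extends $\phi$ by a bijection $V(G)\setminus A\to V_0$ such that $\phi(x)\in N(\phi(y))$ whenever $y$ is a parent of $x\notin A$. It has the following properties, of which the last two assume $A=\emptyset$.
\begin{enumerate}[label=\rm(\alph*)]
\item For each $v\in V_0$, the expected degree of the vertex mapped to $v$ is $O(1)$.
\item Let $S\subseteq V_0$ with $|S|\le L$, and let $T\subseteq N_\Gamma(S)$. The expected number of vertices of $T$ joined to $S$ by a used edge is $2e(G)|S||T|/(p|V_0|^2)\pm O(\alpha)$.
\item Let $\eps>0$ be small. Unless the process has failed, each of the first $\eps n$ vertices is mapped to an unused common neighbour of the images of its parents, and each choice has $1\pm O(\eps)$ times the uniform probability.
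\end{enumerate}
\end{lemma}

Repeating this gives a version of the theorem of~\cite{DegPack}.

\begin{lemma}[packing lemma]\label{lem:pack}
Let $1/n\ll c\ll\xi\ll\alpha,p_0,1/D'$. Let $\Gamma$ be $(\xi,L)$-quasirandom on $V$, and take at most $5n$ tame graphs $G_s$ with at most $e(\Gamma)-p_0n^2$ edges in total. For each in turn, choose a uniformly random set $F_s$ of $n-v(G_s)$ vertices, and run the process of Lemma~\ref{lem:embed}, with $A=\emptyset$, on the unused edges inside $V\setminus F_s$. Very likely all runs succeed, and after each the graph of unused edges is $(\alpha,L)$-quasirandom.
\end{lemma}

The next setting describes how the stars of one level are generated.

\begin{setting}\label{set:level}
Let $|Y|=m$, let $U\subseteq Y$ with $m/4\le|U|\le m/2$, and put $X=Y\setminus U$, $k=\lfloor\eps m\rfloor$ and $b=cm/\log m$. Let $\Gamma,\Gamma'$ be edge-disjoint graphs on $Y$ such that
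\begin{equation}\label{eq:joint}
|N_\Gamma(S)\cap N_{\Gamma'}(S')\cap W|=(1\pm3\xi)p^{|S|+|S'|}|W|
\end{equation}
for $W\in\{Y,U\}$ and disjoint $S,S'$ with $|S|+|S'|\le L$.

There are $k$ guests $s\in\Sigma$. Each has an ordered graph $A_s$ on $O(\eps m)$ vertices, with at most $D'$ parents at each vertex. It also has $k$ \emph{leaf sets} of size $d_0$ and $k$ of size $d_1$ in $A_s$, and no vertex lies in more than $b$ of them. Vertices in leaf sets are \emph{anchors}. The sets $F_s\subseteq Y$ are independent uniformly random sets of size $2k$.

Embeddings $\phi_s\colon A_s\to Y$ are revealed guest by guest and vertex by vertex. Given all the $F_s$ and the past, a vertex $x$ of $A_s$ is mapped to a common $\Gamma$-neighbour of the images of its parents outside a set $M_x$, and each choice has $1\pm O(\eps)$ times the uniform probability. The set $M_x$ has size $O(\eps m)$, and contains $F_s$ and the earlier images under $\phi_s$. If $x$ is an anchor, its only other members are the $Q_s$-neighbours of the images of the parents of $x$. Here $Q_s$ is a graph of maximum degree $O(\eps m)$ determined before guest $s$.

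Let $\cS$ be the star system given by the images of the leaf sets.
\end{setting}

\begin{lemma}[level lemma]\label{lem:level}
Assume Setting~\ref{set:level}, where $1/m\ll c\ll\xi\ll\gamma'\le\gamma\ll\eps$ and $\eps$ is small in terms of the basic constants. With probability at least $1-1/m$, for every integer $0\le a\le\gamma m^2$ there is $R\subseteq\Gamma'$ with the following properties.
\begin{enumerate}[label=\rm(L\arabic*)]
\item\label{L1} $(R,\cS)$ is balanced, $\Delta(R)\le\eps m$, and $\Gamma'-R$ is $(\gamma',L)$-quasirandom.
\item\label{L2} The number $a'=a+e(R)-e(\cS)$ satisfies $m\le a'\le\gamma'm^2$ and $d\mid2(a'-a)$.
\item\label{L3} Let $J$ be a $d$-divisible graph on $Y$ with $a$ edges and $\Delta(J)\le\gamma m$, edge-disjoint from $R$. Then there is $J'\subseteq(R\cup J)[U]$ with $\Delta(J')\le\gamma'm$ such that $\cS$ decomposes $(R\cup J)-J'$.
\end{enumerate}
\end{lemma}

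The graph $J'$ is automatically $d$-divisible and has $a'$ edges.

\begin{lemma}[absorber lemma]\label{lem:absorb}
Let $W\subseteq V$ and $a\ge d^2$, where $d\mid2a$ and $1/n\ll1/a,1/|W|$. Let $\Gamma$ be a graph on $V$ in which any $L$ vertices have $\Omega(n)$ common neighbours. Then there are $R\subseteq\Gamma$, with no edge inside $W$, and a star system $\cS$, both of size bounded in terms of $a$ and $|W|$, such that
\begin{enumerate}[label=\rm(\alph*)]
\item $(R,\cS)$ is balanced and $e(\cS)=e(R)+a$;
\item $\cS$ decomposes $R\cup J$ for every $d$-divisible graph $J$ on $W$ with $a$ edges;
\item each guest has at most three stars, and their leaf sets are disjoint;
\item the leaf sets span cliques of $\Gamma$, and these cliques and $R$ are pairwise edge-disjoint.
\end{enumerate}
\end{lemma}

\section{Proof of the main theorem}\label{sec:main}

Write $V=V(H)=\{v_1,\dots,v_n\}$ and $\Delta=cn/\log n$.

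\subsection{Preparing the guests}

While two guests each have at most $n/4$ non-isolated vertices, replace them by their vertex-disjoint union. This preserves the hypotheses, and leaves at most $5n$ guests. At least $\mu n/2$ of them have $\irr(G_s)\ge\mu n/10$. Each guest has at most $\mu n/20$ vertices of degree above $D_1$. So there are $d_0<d_1\le D_1$ such that $\Omega(n)$ guests contain an independent set with $\Omega(n)$ vertices of each of these two degrees. Call these guests \emph{rich}.

Let $g$ be the largest divisor of $d$ modulo which the family fits $H$. For each prime dividing $d/g$, take its least power $q$ that does not divide $g$, and let $\mathcal Q$ be the set of these $q$. By the maximality of $g$ and \ref{I2}, we have $\sum_s\irr_q(G_s)\ge Kn$ for $q\in\mathcal Q$.

Fix $q\in\mathcal Q$ and a guest $G$. Take the $\lceil\eps_1\irr_q(G)\rceil$ vertices of least degree outside a largest residue class modulo $q$. Their total degree is $O(\eps_1n)$. Keep an independent subset containing a $1/(D+1)$ fraction of them. The largest class has $\Omega(n)$ vertices of bounded degree. So we can give each kept vertex $x$ its own partner $y$ among those, such that all these vertices together are independent.

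Apply Lemma~\ref{lem:order} to the vertices of these \emph{pairs}, obtaining a set $A$. Keep only the pairs with at most $8D$ neighbours in $A$; this is at least half of them. Finally keep, over all guests, only the pairs with the most common value $t_q$ of $\deg x-\deg y$ modulo $d$. There remain $\Omega(\eps_1Kn)$ pairs. Since $g\mid t_q$ and $q\nmid t_q$, the residues $t_q$ generate $g\mathbb Z_d$.

Assign each guest independently to at most one class $(q,j)\in\mathcal Q\times[3]$, choosing each class with probability $\eps_1$. A guest in class $(q,j)$ is a \emph{switching guest}, and uses its pairs for $q$. By Lemma~\ref{lem:freedman} we may assume that there are $O(\eps_1n)$ switching guests, and that each class has at least $\sqrt Kn$ pairs.

\subsection{Preparing the host}

Give each edge of $H$ one of nine equally likely labels: a colour in $[7]$, or one of its two orientations. This gives graphs $\Gamma_1,\dots,\Gamma_7$ and an oriented graph $\vec\Gamma$. Let $9p$ be the density of $H$. Choose a random equipartition $V=V_1\cup V_2\cup V_3$. Choose also random disjoint sets $W_1,\dots,W_\ell$ with $|W_i|=\lfloor n/2^i\rfloor$, where $\ell$ is maximal with $|W_\ell|\ge m_0$.

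Take $j\le L$ distinct vertices, and for each take its neighbourhood in some colour, or its in- or outneighbourhood. By Chernoff's bound we may assume that the intersection of these sets always meets $W$ in $(1\pm3\xi)p^j|W|$ vertices, in each of the following cases:
\begin{itemize}
\item $W$ is one of $V,V_1,V_2,V_3$;
\item $W=W_i$ and $|W_i|\ge c^{-1/2}\log n$;
\item $W=W_i$ and the $j$ vertices lie in $W_{i-1}\cup W_i\cup W_{i+1}$.
\end{itemize}
In the last case the failure probability for $i$ is $O(|W_i|^L)e^{-\Omega(\xi^2|W_i|)}$, and these sum to a small number.

For $0\le i<\ell$, \emph{level $i$} has vertex set $Y_i$ of size $m_i$, where $Y_0=V$ and $Y_i=W_i\cup W_{i+1}$ for $i\ge1$. It has $U=W_{i+1}$ and $\gamma'=\gamma_1/9$. Level $0$ uses $(\eps,\gamma)=(\eps_0,\gamma_0)$ and $(\Gamma,\Gamma')=(\Gamma_1,\Gamma_2)$. The other levels use $(\eps_1,\gamma_1)$ and $\Gamma=\Gamma_3[Y_i]$, and $\Gamma'$ is $\Gamma_4[Y_i]$ or $\Gamma_5[Y_i]$ according to the parity of $i$.

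Give each level its own $k=\lfloor\eps m\rfloor$ rich non-switching guests, where $m=m_i$. In each, greedily select $2k$ vertices of degree $d_0$ and $2k$ of degree $d_1$ from its independent set, so that no vertex has more than $b$ selected neighbours. This is possible since the vertices at this limit exclude only $O(k\Delta/b)=O(\eps n)$ choices. Delete the selected vertices, and apply Lemma~\ref{lem:order} to the union of their neighbourhoods, obtaining $A_s$.

Call a vertex of $A_s$ \emph{heavy} if it has more than $\sqrt c\,m/\log m$ neighbours in $A_s$. Only $O(\eps\sqrt c\,m)<k$ selected vertices have a heavy neighbour. Let $I_s$ consist of $k$ selected vertices of each degree that have none. Their neighbourhoods are the leaf sets. Reinsert the other selected vertices just after $A_s$. The core $G_s-I_s$ is then tame.

\subsection{Embedding the cores and the switching guests}

Embed the cores of level $0$ into $\Gamma_1$ by Lemma~\ref{lem:pack}, with $\alpha=\eps_1$. The used edges then always have maximum degree $O(\eps_0n)$. By Lemma~\ref{lem:embed}(c), we are in Setting~\ref{set:level}. Here and below, if a process fails, we continue to embed the sets $A_s$ uniformly with $Q_s$ empty. This convention only ensures that Setting~\ref{set:level} always applies.

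Next we embed the cores of levels $1,\dots,\ell-1$ and then the switching guests, one at a time. For each we first embed an initial segment of \emph{roots}, as described below. We then apply Lemma~\ref{lem:embed} with a small basic constant $\alpha$. It uses the unused edges of $\Gamma_7$, and $N(u)$ is the unused outneighbourhood of $u$ when $u$ is the image of a root. We declare failure if this stage uses more than $C\eps_1n$ edges at some vertex, for a suitable basic $C$. Until then, \ref{E1} holds.

\smallskip\noindent\emph{Cores of level $i\ge1$.}
The roots are $A_s$. Choose $F_s\subseteq Y_i$ at random. Embed each root uniformly into an unused vertex of $Y_i\setminus F_s$, using unused edges of $\Gamma_3$, with one restriction. A heavy root avoids each vertex at which earlier heavy roots of this level have already used more than $\eps_1m_i$ edges of $\Gamma_3$. This excludes $O(\eps_1m_i)$ vertices, and ensures that heavy roots use $O(\eps_1m_i)$ such edges at any vertex. By Lemma~\ref{lem:freedman} the same very likely holds for the other roots; otherwise we declare failure. The only earlier level to use edges of $\Gamma_3[Y_i]$ is level $i-1$, and it obeys the same bound. So we are in Setting~\ref{set:level}.

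We check \ref{E2}. If $|W_{i+1}|<c^{-1/2}\log n$, then the roots have total degree $O(\sqrt c\,n)$, which suffices. Otherwise fix $v$. Arcs from $Y_i$ to $v$ have been used only by guests of levels $i-1$ and $i$, at most $D'$ by each. So, while $v$ is unused by the present guest, each root lands on an unused inneighbour of $v$ with conditional probability $(1\pm O(\eps_1))p$. Lemma~\ref{lem:prod} shows that \ref{E2} very likely holds.

\smallskip\noindent\emph{Switching guests.}
For each $q\in\mathcal Q$ and $i\in[n-1]$, create $d-1$ \emph{requests} of type $(q,i)$. For a guest $G$ in class $(q,j)$, first embed the vertices of $A$ outside its pairs. Embed them uniformly into $V_j$, using unused edges of $\Gamma_3$. A pair $(x,y)$ \emph{suits} a request of type $(q,i)$ if $v_i,v_{i+1}\notin V_j$ and the images of all neighbours of $x$ and $y$ in $A$ send unused arcs to both $v_i$ and $v_{i+1}$.

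Greedily assign pairs to unserved requests that they suit, using each pair at most once, and using each host vertex at most once for this guest. For each assigned pair, map $x$ to $v_i$ and $y$ to $v_{i+1}$. Add \emph{extra edges} to $G$ so that both are joined to all of $N(x)\cup N(y)$. Edges from earlier roots to $x$ and $y$ use the arcs just mentioned. The roots are all vertices embedded so far, and the unassigned pairs come next in the order. The enlarged guest is tame. The pairs have total degree $O(\eps_1n)$, so \ref{E2} follows from Lemma~\ref{lem:prod} as before.

Very likely every request is served. Indeed, given one of type $(q,i)$, choose $j$ with $v_i,v_{i+1}\notin V_j$. Each root placed in $V_j$ has conditional probability $\Omega(1)$ of sending unused arcs to both vertices. By Lemma~\ref{lem:prod}, very likely $\Omega(\sqrt Kn)$ pairs suit the request. If it stays unserved, each of them serves another request or lies in one of the $O(1)$ guests that serve a request involving $v_i$ or $v_{i+1}$. This accounts for only $O(n)$ pairs, a contradiction.

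It remains to bound the number of edges used at a vertex $v$. A guest of level $i$ contributes $O(n/m_i)$ in conditional expectation through its roots if $v\in Y_i$, and $v$ lies in at most two such sets. Randomly placed roots of a switching guest, and the non-roots of any guest, contribute $O(1)$ per guest. Assigned pairs contribute $O(\Delta)$ in total. By Lemma~\ref{lem:freedman}, the total is very likely $O(\eps_1n)$.

Since $\sum_i1/m_i$ is small, we can fix an outcome in which nothing fails and the conclusion of Lemma~\ref{lem:level} holds for the star system $\cS_i$ of every level.

\subsection{Completing the packing}

Let $a_0=d\lfloor\nu n^2/d\rfloor$. For $i=0,\dots,\ell-1$, apply Lemma~\ref{lem:level} with $a=a_i$ to obtain $R_i$ and $a_{i+1}=a'$. This is allowed since $m_{i+1}\ge m_i/3$. Then apply Lemma~\ref{lem:absorb} to $\Gamma_6$, $W_\ell$ and $a_\ell$, obtaining $R_\ell$ and $\cS_\ell$.

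Realise each guest of $\cS_\ell$ by a new rich guest. This needs at most three vertices of prescribed degrees whose neighbourhoods are disjoint and have no edges between them. To find them, greedily take a large constant number $N$ of vertices of each degree with disjoint neighbourhoods. These neighbourhoods span $O(N)$ edges, so a random choice works. Make the neighbours of the chosen vertices the roots, map them onto the prescribed cliques, and embed the rest of the core as above. Condition \ref{E2} is trivial as there are boundedly many roots.

Consider the edges that are neither used nor in any $R_i$. Split them into those in $\Gamma_1$, those in $\Gamma_2$, and the rest. Each of these three graphs is dense and $(O(\eps_1),L)$-quasirandom. Let $h=O(\eps_1n^2)$ be the number of extra edges. We have
\[\sum_{i=0}^\ell\big(e(\cS_i)-e(R_i)\big)=\sum_{i<\ell}(a_i-a_{i+1})+a_\ell=a_0,\]
so the three graphs together have exactly $a_0-h$ more edges than the remaining guests. Distribute these guests so that each graph has a surplus between $\nu n^2/4$ and $\nu n^2$. Order them by Lemma~\ref{lem:order} and pack them by Lemma~\ref{lem:pack}. Each of the three leftovers has maximum degree at most $4\nu n$.

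Let $J_0$ consist of these leftovers and the images of the extra edges. It has $a_0$ edges. Each $(R_i,\cS_i)$ is balanced and the family fits $H$ modulo $g$, so $J_0$ is $g$-divisible. For each request of type $(q,i)$ we may exchange the images of $x$ and $y$. This gives another copy of the guest inside the image of the enlarged guest. Modulo $d$, it changes the degrees of $J_0$ by $t_q$ at $v_i$, by $-t_q$ at $v_{i+1}$, and nowhere else. So we can make the degrees of $v_1,\dots,v_{n-1}$ divisible by $d$, one after another. The degree of $v_n$ is then divisible too, because $d\mid a_0$.

Now $J_0$ is $d$-divisible and $\Delta(J_0)\le\gamma_0n$. Successive applications of \ref{L3} give graphs $J_1,\dots,J_\ell$ such that $\cS_i$ decomposes $(R_i\cup J_i)-J_{i+1}$. Finally $\cS_\ell$ decomposes $R_\ell\cup J_\ell$. This completes all the embeddings and uses every edge of $H$ exactly once.\qed

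\section{Proofs of the embedding and packing lemmas}\label{sec:embed}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Let $C$ be large in terms of $D'$ and $p_0$, with $\alpha\ll1/C$. Let $B$ be the last $\lceil C\alpha n\rceil$ vertices of $G$, and put $n'=|V_0|$ and $\delta=|B|/n'$. Until the embedding is complete, hidden constants do not depend on $C$.

We maintain numbers $f(v)$ for $v\in V_0$, initially $1$, and put $\omega(v)=\ONE[v\text{ is unused}]/f(v)$. For a set $T$ let $\omega(T)=\sum_{v\in T}\omega(v)$. Let $N_x$ be the intersection of $V_0$ with the sets $N(\phi(y))$ over the parents $y$ of $x$. Embed the vertices $x\notin A\cup B$ in order, mapping $x$ to $v$ with probability
\[P(v)=\omega(v)\ONE[v\in N_x]/\omega(N_x).\]
Then multiply each $f(v)$ by $1-P(v)$. Thus each $\omega(v)$ is a martingale. Stop with failure if an unused $v$ has $f(v)<\delta/2$, or if some set in \ref{E1} has $\omega$-weight outside $(1\pm2\alpha)p^{|S|}n'$.

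A step changes $\omega(T)$ by $O(1/\delta)$. By Azuma's inequality, the second kind of failure very likely does not occur. While $v$ is unused, embedding $x$ decreases $f(v)$ by
\[
\frac{\ONE[v\in N_x]}{\omega(N_x)}=(1\pm3\alpha)\frac{\Pi_x(v)}{n'},\qquad\text{where }\Pi_x(v)=\prod_{y\text{ parent of }x}p^{-1}\ONE[v\in N(\phi(y))].
\]
For $y\notin A$, the factor of $y$ has conditional expectation $\omega(N_y\cap N(v))/(p\,\omega(N_y))=1\pm5\alpha$. Define it to be $1$ if $v$ is already used or the process has stopped. By Lemma~\ref{lem:prod} and \ref{E2}, very likely
\begin{equation}\label{eq:cover}
\sum_{x\in I}\Pi_x(v)=|I|\pm O(\alpha n)\qquad\text{for }I=B\text{ and }I=V(G)\setminus(A\cup B).
\end{equation}
So the first kind of failure does not occur either, and each vertex that is still unused ends with $f(v)=\delta\pm O(\alpha)$.

We now match $B$ to the unused vertices, sending each $x$ into $N_x$. Put $\beta=p^{D'}/4$. Each $N_x$ contains at least $\omega(N_x)\delta/2\ge\beta|B|$ unused vertices. By \eqref{eq:cover}, each unused vertex lies in at least $\beta|B|$ of the sets $N_x$. Let $B'\subseteq B$ have size at least $\beta|B|$. For uniformly random $v\in V_0$, consider $\sum_{x\in B'}\Pi_x(v)$. Only $o(n^2)$ pairs in $B'$ share a parent. So by \ref{E1} this sum has mean $(1\pm\alpha)|B'|$ and variance $O(\alpha)|B'|^2$. Hence only $O(\alpha n)<\beta|B|$ vertices lie outside $\bigcup_{x\in B'}N_x$. Hall's condition follows, and we complete the embedding.

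For $x\notin B$ we have $\Prob[\phi(x)=v]=O(\Exp\,\omega(v)/n)=O(1/n)$. Vertices of $B$ have degree at most $D'$. This proves (a). Each step decreases $f(v)$ by $O(1/n)$, which proves (c).

For (b), let $xy$ be an edge of $G-B$ with $x$ before $y$, and let $uv\in E(\Gamma)$. We claim that
\begin{equation}\label{eq:edge}
\Prob[\phi(x)=u,\ \phi(y)=v]=(1\pm O(\alpha))/(pn'^2).
\end{equation}
Before $x$ is embedded, let $\Xi_x$ be $\omega(u)/n'$ times those factors of $\Pi_x(u)$ that are already revealed. Afterwards let $\Xi_x=\ONE[\phi(x)=u]$. Define $\Xi_y$ likewise for $y$ and $v$, omitting the factor of $x$. Initially $\Xi_x\Xi_y=n'^{-2}$. In conditional expectation this product is multiplied by $1\pm O(\alpha)$ when $x$ or another parent of $x$ or $y$ is embedded. It is multiplied by $(1\pm O(\alpha))/p$ when $y$ is embedded. In any other step the multiplier is $1\pm O_\alpha(n^{-2})$, since
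\[\frac{1-P(u)-P(v)}{(1-P(u))(1-P(v))}=1-O_\alpha(n^{-2}).\]
The product is bounded, so failure affects its expectation negligibly. This proves \eqref{eq:edge}.

A given vertex $u$ receives a vertex of $B$ with probability $O(\alpha)$, because $\ONE[u\text{ unused}]=f(u)\omega(u)$ and $\Exp\,\omega(u)=1$. Hence edges meeting $B$ use $O(\alpha)$ edges at $u$ in expectation. Two given vertices of $G-B$ land on two given host vertices with probability $O_\alpha(n^{-2})$, and $\sum_x\deg(x)^2=o(n^2)$. So the expected number of vertices joined to $S$ by two used edges is $O(\alpha)$. Summing \eqref{eq:edge} now gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Let $p_s$ be the density of the unused graph after $s$ guests. Let $\alpha_s=4\xi e^{Cs/n}$, where $C$ is large in terms of $D'$ and $p_0$. We show that each set $S$ of at most $L$ vertices keeps $p_s^{|S|}n\pm\alpha_sn$ common neighbours.

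Suppose this holds after $s-1$ guests. By Chernoff's bound, very likely Lemma~\ref{lem:embed} applies with error $O(\alpha_{s-1})$. Average its part (b) over $F_s$. The expected loss of common neighbours of $S$ is
\[2e(G_s)|S|p_{s-1}^{|S|-1}/n\pm O(\alpha_{s-1})=\big(p_{s-1}^{|S|}-p_s^{|S|}\big)n\pm O(\alpha_{s-1}).\]
The errors up to time $s$ sum to $O(\alpha_sn/C)\le\alpha_sn/2$. Each loss is $O(cn/\log n)$. By Lemma~\ref{lem:freedman}, the losses very likely sum to within $\xi n$ of their conditional expectations. Together with the initial error of at most $\xi n$, this proves the estimate.
\end{proof}

\section{Proof of the absorber lemma}\label{sec:absorb}

A \emph{selector} for graphs $P_1,\dots,P_j$ is a bounded pair $(R,\cS)$, with $R\subseteq\Gamma$, satisfying (c) and (d) of Lemma~\ref{lem:absorb} and such that $\cS$ decomposes $R\cup P_i$ for each $i$. Our selectors are built from \emph{new} vertices, chosen greedily outside any prescribed bounded set, and each new vertex has at most $L$ adjacency constraints. Every edge of $R$ and of the cliques will have a new end. Thus selectors built in succession are edge-disjoint from each other and from the graphs $P_i$.

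\smallskip\noindent\emph{Step 1: switches.}
Let $S,T,\{u\},\{u'\}$ be disjoint, with $(|S|,|T|)=(d,0)$ or $(1,1)$. Put $j=1$ in the first case and $j=0$ in the second. A \emph{switch} replaces $(u\times S)\cup(u'\times T)$ by $(u'\times S)\cup(u\times T)$. We construct a selector for these two graphs.

For a large constant $h$, take $h+j$ long and $h$ short \emph{rows}, and $h$ long and $h+j$ short \emph{columns}. These will be sets of size $d_1$ or $d_0$. Put the vertices of $S$ in distinct long rows, and $T$ in a long column. The rows and the columns now have equally many empty positions. By the Gale--Ryser theorem (see~\cite{West}), we can fill them with new vertices so that each lies in one row and one column, and no two share both. Choose the new vertices adjacent to $u$ and $u'$, and so that all rows and columns are cliques.

By Hall's theorem, we can pair each row with a disjoint column of the opposite kind. Each such pair forms the two stars of a guest with $F_s=\{u,u'\}$. Let $R$ join $u$ and $u'$ to all the new vertices. Placing all rows at $u$ and all columns at $u'$, or the reverse, gives the two decompositions.

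\smallskip\noindent\emph{Step 2: two graphs.}
Let $P,P'$ be bounded, vertex-disjoint, $d$-divisible graphs with equally many edges. We find a sequence of switches from $P$ to $P'$ in which no removed edge reappears, and all temporary edges lie in $\Gamma$ and have a new end. The selectors for these switches, with the temporary edges added to $R$, then form a selector for $P,P'$.

For each vertex of $P$ in turn, split its current neighbourhood into sets of size $d$, and switch each set to its own new common neighbour. This turns $P$ into a $d$-regular graph on new vertices. Do the same for $P'$.

Any copy of a $d$-regular graph can be moved to any disjoint copy. To do so, choose a third copy on new vertices, in which each vertex is adjacent to the images of its neighbours in all three copies. Move the vertices one at a time to the third copy, and then on to the target.

Finally, up to isomorphism, any two $d$-regular graphs of the same order are joined by a sequence of switches of type $(1,1)$; see~\cite{West}. For each of these switches in turn, embed the union of the graphs before and after it on new vertices, move the current graph there, and switch.

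\smallskip\noindent\emph{Step 3: three graphs.}
Let $P_1,P_2,P_3$ be $d$-divisible with $a$ edges each. Take $d$ disjoint copies of the grid $[3d_1]^d$. Each axis-parallel line gives a guest with three long stars partitioning the line. The $d$ copies of a line share one set $F_s$ of three further vertices. Embed many disjoint copies of this structure on new vertices, so that the leaf sets are cliques and each line is completely joined to its set $F_s$.

The three cyclic ways of placing the stars give edge-disjoint $d$-divisible graphs $E_1,E_2,E_3$ of equal size. Let $B$ be a $d$-regular graph on new vertices with $e(E_1)-a$ edges. It exists since this number is large and $d$ divides its double. By Step 2, take a selector for $E_i$ and $P_i\cup B$ for each $i$. Combine these with the grid guests, and add $B,E_1,E_2,E_3$ to $R$. To cover $P_i$, let the grid guests cover $E_i$, let the $i$th selector cover $P_i\cup B$, and let the other two selectors cover their graphs $E_j$.

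\smallskip\noindent\emph{Step 4: many graphs.}
Let $Q$ be a $d$-regular graph with $a$ edges on new vertices. Selectors for $P_1,\dots,P_{j-2},Q$ and for $Q,P_{j-1},P_j$, with $Q$ added to $R$, form a selector for $P_1,\dots,P_j$. By induction, any bounded list of $d$-divisible graphs with $a$ edges has a selector. Apply this to all such graphs on $W$, together with one $d$-regular graph with $a$ edges. This gives (b)--(d), and (a) follows because the list is not empty.\qed

\section{Proof of the level lemma}\label{sec:level}

Choose constants $\xi\ll\eta\ll\theta_1\ll\theta_2\ll\dots\ll\theta_7\ll\gamma'$.

\subsection{Two matching lemmas}

Suppose that each \emph{demand} $i$ has a nonempty family $\mathcal O_i$ of \emph{options}, and each option occupies between $1$ and $h$ \emph{resources}. For a set $T$ of resources, let $\beta_i(T)$ be the fraction of the options of $i$ that meet $T$.

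\begin{lemma}[selection lemma]\label{lem:select}
Let $\delta\le1/(10h)$, and suppose that $\sum_{i\in I}\beta_i(T)\le\delta(|I|+|T|)$ for all $I$ and $T$. Then we can choose pairwise disjoint options, one for each demand. There are also probability distributions on the $\mathcal O_i$, with atoms at most $2/|\mathcal O_i|$, which put total weight at most $4h\delta$ on each resource.
\end{lemma}
\begin{proof}
For any $T$, at most $4\delta|T|$ demands have $\beta_i(T)\ge1/2$. Haxell's theorem~\cite{Haxell} says that disjoint options exist if, for every nonempty $I$, no set of at most $(2h-1)(|I|-1)$ resources meets all options of all demands in $I$. This condition therefore holds.

Next let $\psi\ge0$ be a function on resources with sum $1$. Let $\tau_i$ be least such that at least half of the options of $i$ have $\max\psi\le\tau_i$. Then
\[\sum_i\tau_i=\int_0^\infty|\{i:\tau_i>\tau\}|\,d\tau\le4\delta\int_0^\infty|\{\psi>\tau\}|\,d\tau=4\delta.\]
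The uniform distributions on those options have total $\psi$-cost at most $4h\delta$. The minimax theorem gives the second assertion.
\end{proof}

The next lemma is a variant of R\"odl's nibble~\cite{Rodl} which allows the large pair weights that we meet.

\begin{lemma}[rounding lemma]\label{lem:round}
Let $1/m,\delta\ll\eta,1/h$. Take a hypergraph with at most $m^3$ vertices and edges of sizes between $2$ and $h$. Let $x\ge0$ be edge weights under which each vertex has weight in $[1-2\eta,1-\eta]$, and each pair of vertices has weight at most $\delta'=\delta/\log m$. Given at most $m^3$ vertex sets of size at most $m$, some matching misses at most $4\eta m$ vertices of each.
\end{lemma}
\begin{proof}
Hidden constants here depend on $\eta$ and $h$. Start with $f(v)=1$, put $\omega(v)=\ONE[v\text{ is uncovered}]/f(v)$, and let $\omega_A=\prod_{v\in A}\omega(v)$. Process the edges in a fixed order. Select $e$ with probability $P_e=x(e)\omega_e$, and then multiply $f(v)$ by $1-P_e$ for $v\in e$. Stop if an uncovered vertex has $f(v)<\eta/2$. Until then $P_e=O(x(e))=O(\delta')$.

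If $e$ meets $A$, then processing $e$ multiplies $\omega_A$ in expectation by $(1-P_e)^{1-|e\cap A|}$. So for $|A|\le h$, the total drift of $\omega_A$ is $O(\delta')$.

Consider a sum $\sum_ja_j\omega_{A_j}$ in which each term is frozen at some fixed time. Assume that $|A_j|\le h$, that the $a_j\ge0$ have sum at most $1$, and that the sets containing any one vertex have total weight at most $\delta'$. Let $w_e\le h\delta'$ be the total weight of the sets meeting $e$. Processing $e$ changes the sum by $O(w_e)$, with conditional variance $O(x(e)w_e^2)$. Since $\sum_ex(e)w_e\le h$, Freedman's inequality shows that the sum stays within $\eta/2$ of $\sum_ja_j$, except with probability $m^{-10}$.

While $v$ is uncovered, $1-f(v)$ is the sum of $x(e)\omega_{e-v}$ over the processed edges $e\ni v$, each term taken just before $e$ is processed. So with high probability the process does not stop, and each uncovered vertex ends with $f(v)\le3\eta$. Likewise $m^{-1}\sum_{v\in T}\omega(v)\le1+\eta/2$ for each given set $T$. Hence at most $3\eta\sum_{v\in T}\omega(v)\le4\eta m$ vertices of $T$ are uncovered.
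\end{proof}

\subsection{Properties of the stars}

Two elements are \emph{linked} if they form a slot or an edge of $\Gamma'$. We number the leaves of a star in the order of $A_s$.

\begin{claim}\label{cl:stats}
Very likely the following hold for $W\in\{Y,U\}$ and $i\in\{0,1\}$.
\begin{enumerate}[label=\rm(S\arabic*)]
\item\label{S1} For each set $A$ of at most $2r$ elements, $(1\pm O(\eps))p^{|A\cap Y|}(2\eps)^{|A\cap\Sigma|}|W|$ vertices of $W$ are linked to all of $A$. Any two vertices lie in $(1\pm O(\eps))(2\eps)^2k$ of the sets $F_s$.
\item\label{S2} Let $z$ be an element, and let $C\subseteq Y\setminus\{z\}$ have size at most $2$, with $C\subseteq F_z$ if $z\in\Sigma$. Put $\tau=p^{|C|}|W|/m$. Count the stars $S\ni z$ with $d_i$ leaves such that $S-z$ lies in $W\cup\Sigma$ and is completely linked to $C$. Up to a factor $1\pm O(\eps)$, their number is
\[k\tau^{d_i}\ \text{ if }z\in\Sigma,\qquad d_ik^2m^{-1}(2\eps)^{|C|}\tau^{d_i-1}\ \text{ if }z\in Y.\]
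In particular, each element lies in at most $m$ stars.
\item\label{S3} Any two elements lie together in at most $20b$ stars.
\item\label{S4} For each set $Z$ of elements, at most $O(|Z|^2)+\sqrt c\,m|Z|$ stars contain two members of $Z$.
\item\label{S5} For $\Sigma'\subseteq\Sigma$ and $Z_1,\dots,Z_{d_i}\subseteq Y$, at most $O(|\Sigma'|k\prod_j(|Z_j|/m))+\eta m^2$ stars with $d_i$ leaves have their guest in $\Sigma'$ and their $j$th leaf in $Z_j$ for all $j$.
\item\label{S6} Let $\Sigma'\subseteq\Sigma$ and $Z\subseteq Y$. Suppose that $|Z|\ge\eta m$, and that $|Z\cap M_x|\le p^{D'}|Z|/4$ for all anchors $x$. Then $Z\cup\Sigma'$ contains at least $\Omega(|\Sigma'|k(|Z|/m)^{d_i})-\eta m^2$ stars with $d_i$ leaves.
\end{enumerate}
\end{claim}
\begin{proof}
Property \ref{S1} follows from \eqref{eq:joint} and Chernoff's bound. Now condition on the sets $F_s$. A vertex with $j$ parents takes each permitted image with probability $(1\pm O(\eps))/(p^jm)$. If $C\subseteq F_s$, then by \eqref{eq:joint} each vertex of $A_s$ lands in $W\cap N_{\Gamma'}(C)$ with conditional probability $(1\pm O(\eps))\tau$. So Lemma~\ref{lem:prod} gives \ref{S2} for $z\in\Sigma$.

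Let $z\in Y$. We may assume that $(1\pm O(\eps))(2\eps)^{|C|}k$ guests have $C\subseteq F_s$ and $z\notin F_s$. Fix one, a leaf set of size $d_i$, and a member $x$ with $j$ parents. We want $x$ to land on $z$ and the other members to land in $W\cap N_{\Gamma'}(C)$. For this, no earlier vertex may land on $z$, and each parent of $x$ must land in $N_\Gamma(z)\setminus N_{Q_s}(z)$.

Condition on any history that has met these requirements so far. Up to factors $1\pm O(\eps)$, the next step meets them with probability $p$ for a parent of $x$, $\tau$ for another member, $p\tau$ for a vertex that is both, and $1/(p^jm)$ for $x$. Each of the other $O(\eps m)$ steps meets them with probability $1-O(1/m)$. The product is $(1\pm O(\eps))\tau^{d_i-1}/m$. A guest has at most $b$ stars at $z$, so Lemma~\ref{lem:freedman} gives \ref{S2}.

For two given vertices, each guest contributes at most $b$ stars, and the conditional expectations sum to $O(1)$. The second bound of Lemma~\ref{lem:freedman} gives failure probability at most $m^{-10}$ for each pair. The same holds with any larger constant in place of $20$, but this bound is all we need; for \ref{S3}, read ``very likely'' in this sense.

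For \ref{S4}, let $Y_x$ count the stars of the anchor $x$ that already have an element in $Z$, if $x$ lands in $Z$, and let $Y_x=0$ otherwise. The guest counts as the first element of a star. We have $Y_x\le b$. If \ref{S2} holds, the conditional expectations sum to at most $d_1m|Z|\cdot O(|Z|/m)$. So Lemma~\ref{lem:freedman} bounds the failure probability by $\exp(-\sqrt c\,m|Z|/b)=m^{-|Z|/\sqrt c}$. This allows a union bound over $Z$.

For fixed sets in \ref{S5}, Lemma~\ref{lem:prod} gives failure probability $\exp(-\Omega(\eta^2m^2/b))$. This allows a union bound over the $2^{O(m)}$ choices.

For \ref{S6}, fix $Z$. Call an anchor \emph{bad} if the images of its parents have fewer than $p^{D'}|Z|/2$ common $\Gamma$-neighbours in $Z$. By Chebyshev's inequality and the degrees and codegrees of $\Gamma$, only an $O(\xi)$ fraction of all tuples have so few. So each guest has $O(\xi m)$ stars with a bad anchor in conditional expectation. By Lemma~\ref{lem:freedman}, there are at most $\eta m^2/2$ such stars in total, except with probability $8^{-m}$. Apply Lemma~\ref{lem:prod} to the factors $\ONE[\phi_s(x)\in Z]$, replacing a factor by $1$ when fewer than $p^{D'}|Z|/4$ vertices of $Z$ are permitted for $x$. Each has conditional expectation $\Omega(|Z|/m)$. Under the hypothesis of \ref{S6}, only factors of bad anchors are replaced. A union bound finishes the proof.
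\end{proof}

These properties hold with probability at least $1-1/m$, and we now fix a system that has them. The next claim provides the hypothesis of Lemma~\ref{lem:select}.

\begin{claim}\label{cl:block}
Let $c\le\theta\le1$. Take a set of links, each written $uz$ with $u\in Y$, such that every element is in at most $\theta m$ of them. Regard each as a demand whose options are at least $\kappa m$ stars $S\ni z$. An option occupies $S$ and the links $u\times(S-z)$. Then $\sum_{i\in I}\beta_i(T)=O(\sqrt\theta/\kappa)(|I|+|T|)$.
\end{claim}
\begin{proof}
Each star is an option for at most $r\theta m$ demands, which deals with the stars in $T$. For $u\in Y$, let $Z_u=\{z:uz\in I\}$ and $T_u=\{z:uz\in T\}$. Count the pairs $(z,S)$ with $z\in Z_u\cap S$ such that $S-z$ meets $T_u$. If $|T_u|\le\sqrt\theta m$, then \ref{S4} bounds their number by $O(\sqrt\theta m)(|Z_u|+|T_u|)$. Otherwise there are at most $m|Z_u|\le\sqrt\theta m|T_u|$. Sum over $u$.
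\end{proof}

\subsection{The reserved graph}

Given $a$, define $\rho$ by $\rho\binom m2=e(\cS)-a-\theta_7m^2$. Then $\rho=(1\pm O(\eps))\cdot2(d_0+d_1)\eps^2$. Put each slot and each edge of $\Gamma'$ independently into at most one of the following classes.
\begin{center}
\begin{tabular}{cll}
class & eligible links & probability\\\hline
$B_1$ & between $X$ and $U\cup\Sigma$ & $\theta_1$\\
$B_2$ & meeting $U$ & $\theta_2$\\
$B_4$ & inside $U\cup\Sigma$ & $\theta_4$\\
$B_6$ & inside $U$ & $\theta_6$\\
$P$ & meeting $U$ & $\theta_6$\\
$B_*$ & edges & $\rho/p$
\end{tabular}
\end{center}
Add all remaining slots to $B_*$. Let $\sigma_v=\Theta_\eps(\theta_1m)$ be the number of slots of $B_1$ at $v\in X$.

For $v\in X$, let $\cS_v$ be the long stars whose only leaf in $X$ is $v$. For $s\in\Sigma$, let $\cS_s$ be the stars of $s$ with all leaves in $U$. By \ref{S2}, each of these families has size $\Theta_\eps(m)$. In each $\cS_z$ choose disjoint uniformly random subfamilies $\cD_z$ and $\cH_z$, treating $X$ before $\Sigma$, with sizes
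\begin{align*}
|\cD_v|&=\lfloor\theta_3m\rfloor,&|\cH_v|&=\#\{\text{edges of }B_1\cup B_2\text{ at }v\}-\lfloor(d_0+d_1)\sigma_v/2\rfloor,\\
|\cD_s|&=\lfloor\theta_5m\rfloor,&|\cH_s|&=\#\{\text{slots of }B_1\cup B_2\cup B_4\text{ at }s\}-\#\{\text{stars of }s\text{ in }\textstyle\bigcup_v\cH_v\}.
\end{align*}
Very likely $|\cH_v|=\Theta(\theta_2m)$ and $|\cH_s|=\Theta_\eps(\theta_4m)$. Also, each element lies in $O_\eps(\theta_jm)$ stars of $\bigcup\cH_v$, $\bigcup\cD_v$, $\bigcup\cH_s$ and $\bigcup\cD_s$, for $j=2,3,4,5$ respectively. Let $\cS_*$ consist of all the other stars.

Restrict a count in \ref{S2} by requiring the links to $C$ to lie in a given class. By \ref{S3}, each link affects at most $20b$ of the stars counted. So by McDiarmid's inequality the restricted count is very likely within $\eta m$ of its mean. Chernoff's bound handles \ref{S1} and the passage to random subfamilies. We may therefore assume the following.
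\begin{enumerate}[label=\rm(R\arabic*)]
\item\label{R1} For $W=Y$, properties \ref{S1} and \ref{S2} hold for the links of $B_*$ and the stars of $\cS_*$, with $\rho$ in place of $p$. Any two vertices have $O(\eps\rho^2m)$ common $B_*$-neighbours in each $M_x$.
\item\label{R2} For distinct $u,v\in X$, at least $\theta_1^rm$ stars $S\in\cH_v$ have $u\times(S-v)\subseteq B_1$.
\item\label{R3} For each slot $vs$ with $v\in X$, at least $\theta_2^rm$ long and at least $\theta_2^rm$ short stars $S\in\cH_s$ have $v\times(S-s)\subseteq B_2$. For each star $S$, at least $\theta_2^{r+1}m$ vertices $u\in U$ have $u\times S\subseteq B_2$.
\end{enumerate}

Next we give each star $S$ in $\bigcup_z\cD_z$ a \emph{home} $h(S)\in U$, so that the sets $h(S)\times S$ are disjoint subsets of $P$. Put $(\theta,\theta',B)=(\theta_3,\theta_4,B_4)$ for $z\in X$, and $(\theta,\theta',B)=(\theta_5,\theta_6,B_6)$ for $z\in\Sigma$. We require that each vertex is the home of at most $\sqrt\theta m$ stars of each of these two kinds, and the following.
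\begin{enumerate}[label=\rm(R\arabic*),start=4]
\item\label{R4} Let $z\in X\cup\Sigma$, $S'\in\cS_z$ and $u\in U$, with $u\in F_z$ if $z\in\Sigma$. Then at least $\theta^2m$ stars $S\in\cD_z$ have $u\times(S-z)\subseteq B$ and $h(S)\times(S'-z)\subseteq B$.
\end{enumerate}
Choose the homes one at a time, uniformly among the valid choices, treating $X$ first. While the bound on the number of homes holds, earlier choices rule out $O(\sqrt\theta m)$ homes for a star. So by \ref{S1} it has at least $\theta_6^{r+1}m$ choices. There are at most $\theta m^2$ stars of the present kind, so by Lemma~\ref{lem:freedman} the bound very likely persists.

By the estimates above and \ref{S3}, at least $\theta\theta'^rm$ stars $S\in\cD_z$ satisfy $u\times(S-z)\subseteq B$ and $S\cap S'=\{z\}$. By \ref{S1} and Chernoff's bound, each of them has at least $\theta'^{2r}m$ valid choices with $h(S)\times(S'-z)\subseteq B$. As $\theta\ll\theta'$, Lemma~\ref{lem:freedman} shows that \ref{R4} very likely holds. Fix such homes, and let $P'$ be the links of $P$ that they do not use.

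Finally we add a graph $Q$ of unclassified edges of $\Gamma'$, and let $R$ consist of $Q$ and all classified edges. First take a random such graph, of the size that makes
\begin{equation}\label{eq:count}
a+e(Q)+\#\{\text{edges in }B_*\cup P'\}=e(\cS_*)\pm O(m).
\end{equation}
By the choice of $\rho$ it has $(1\pm\frac12)\theta_7m^2$ edges, and we may assume $\Delta(Q)=O(\theta_7m)$.

If $d>1$, we now enforce \eqref{eq:bal}. The right sides of \eqref{eq:bal} sum to $k^2(d+4d_0)$, which is even if $d$ is even. So the required increases in degree can be chosen to be at most $2d$ each and to have even sum. To increase the degrees of $v$ and $w$ by one, where possibly $v=w$, add a copy of $K_{d+1}$ minus an edge $xy$, together with $vx$ and $wy$. These $O(m)$ graphs can be added to $Q$ greedily, using each vertex at most $\sqrt m$ times. Then \eqref{eq:count} still holds.

The graph $R$ is a random subgraph of $\Gamma'$ of density about $\rho$, together with a graph of maximum degree $O(\theta_7m)$. So we may assume \ref{L1}. By \eqref{eq:count}, $a'$ equals, up to $O(m)$, the number of edges in $B_1\cup B_2\cup B_4\cup B_6$ minus the number of leaves of the stars in $\bigcup_z\cH_z$. Hence $a'=\Theta(\theta_6m^2)$. Summing \eqref{eq:bal} gives $2e(R)\equiv4d_0k^2\equiv2e(\cS)\pmod d$. This proves \ref{L2}.

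\subsection{A fractional decomposition}

We first prove the expansion inequality, in its dual form. Fix distinct $u,u'\in Y$. Let $N\subseteq Y$ and $\Sigma'\subseteq\Sigma$ be their common $B_*$-neighbours. Let $\cT_i$ be the stars of $\cS_*$ inside $N\cup\Sigma'$ with $d_i$ leaves. Put $\rho_i=2\eps\rho^{d_i}$. By \ref{R1},
\[|N|=\Theta(\rho^2m),\qquad|\Sigma'|=\Theta(\eps^3m),\qquad|\cT_i|=\Theta(\eps^2\rho_i^2m^2).\]
Define measures by $\lambda(w)=1/|N|$ on $N$, $\lambda(s)=1/|\Sigma'|$ on $\Sigma'$, and $\pi(S)=1/(2|\cT_i|)$ on $\cT_i$.

\begin{claim}\label{cl:solve}
For every function $g$ on $N\cup\Sigma'$ with $|g|\le\lambda$, there is a function $y$ on $\cT_0\cup\cT_1$ with $|y|=O(\pi)$ and $\sum_{S\ni z}y(S)=g(z)$ for all $z$.
\end{claim}

It is important that the hidden constant does not depend on $\eps$.

\begin{proof}
By duality, it suffices to show that every real function $\psi$ on $N\cup\Sigma'$ satisfies
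\[\|\psi\|:=\sum_z\lambda(z)|\psi(z)|=O(\Exp_\pi|\psi(S)|),\qquad\text{where }\psi(S)=\sum_{z\in S}\psi(z).\]
There are basic constants $C$ and $0<\beta<1/2$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\pi(z\in S)\ge\lambda(z)/C$ for each $z$.
\item $\pi(|S\cap Z|\ge2)\le\lambda(Z)/(2r^2C)$ whenever $\lambda(Z)\le2\beta$.
\item If $Z\subseteq N$ and $Z'\subseteq\Sigma'$ both have measure $\Omega(1)$, then $Z\cup Z'$ contains an $\Omega(1)$ fraction of each $\cT_i$.
\end{enumerate}
Indeed, (i) follows from \ref{R1}. The probability in (ii) is $O_\eps(\lambda(Z)+\sqrt c)\lambda(Z)$ by \ref{S4}, which suffices when $\lambda(Z)\le\sqrt\eta$. It is $O(\lambda(Z)^2)+O_\eps(\eta)$ by \ref{S5}, which suffices otherwise. For (iii), \ref{R1} gives $|Z\cap M_x|=O(\eps)|Z|$. So \ref{S6} applies, and at most $\gamma m^2$ stars lie outside $\cS_*$.

Let $t_N$ be least such that $\{|\psi|>t_N\}$ has measure at most $\beta$ in $N$. Define $t_\Sigma$ likewise for $\Sigma'$, and let $t=\max(t_N,t_\Sigma)$. Let $\psi_1(S)\ge\psi_2(S)$ be the two largest values of $|\psi|$ on $S$, with $\psi_2(S)=0$ if $|S|=1$. Then
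\[|\psi(S)|\ge(\psi_1(S)-t)_+-r(\psi_2(S)-t)_+-rt.\]
Apply (i) and (ii) to the sets $\{|\psi|>\tau\}$ and integrate over $\tau\ge t$. This gives
\[\Exp_\pi|\psi(S)|\ge\frac{\|\psi\|-2t}{2rC}-rt.\]
It remains to show that $\Exp_\pi|\psi(S)|=\Omega(t)$. We may assume $t=1$.

If $t_N\le1/(2r)$, apply (iii) to the vertices with $|\psi|\le t_N$ and the guests with $|\psi|\ge1$. Stars on these have $|\psi(S)|\ge1/2$.

Otherwise, after changing sign if necessary, a set $Z_0\subseteq N$ of measure at least $\beta/2$ has $\psi\ge1/(2r)$. At least half of the guests have $|\psi|\le1$. If $\psi\ge2$ on half of $Z_0$, then long stars on these vertices and guests have $\psi(S)\ge1$, and (iii) applies. If not, there are $Z\subseteq Z_0$ and $Z'\subseteq\Sigma'$, of measure $\Omega(1)$, on which $\psi$ is within $1/(10r^2)$ of numbers $\tau\ge1/(2r)$ and $\tau'$ respectively. One of $\tau'+d_0\tau$ and $\tau'+d_1\tau$ has absolute value at least $1/(4r)$. Stars of the corresponding size in $Z\cup Z'$ have $|\psi(S)|\ge1/(10r)$, and again (iii) applies.
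\end{proof}

Now let $J$ be as in \ref{L3}, and put $E_0=E(J)\cup E(Q)\cup P'$. Each element is in at most $2\gamma m$ links of $E_0$. By the choice of $|\cH_s|$, each guest has as many slots in $B_*\cup E_0$ as it has stars in $\cS_*$.

\begin{claim}\label{cl:frac}
The placements $(S,u)$ with $S\in\cS_*$ and $u\times S\subseteq B_*\cup E_0$ can be given nonnegative weights, each $O_\eps(1/m)$, so that every star of $\cS_*$ and every link of $B_*\cup E_0$ has total weight $1\pm O_\eps(1/m)$.
\end{claim}
\begin{proof}
Regard each link $uz$ of $E_0$ as a demand, choosing either end as $u$ if it is an edge. Its options are the stars $S\ni z$ of $\cS_*$ with $u\times(S-z)\subseteq B_*$. There are $\Omega_\eps(m)$ of them, by \ref{R1}. Claim~\ref{cl:block} and Lemma~\ref{lem:select} give weights $O_\eps(1/m)$ under which each link of $E_0$ has weight $1$, while each star and each link of $B_*$ has weight at most $\eps$.

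Bring each star $S$ up to weight $1$ by spreading the remainder evenly over its placements inside $B_*$. If $S$ has $d_i$ leaves, there are $(1\pm O(\eps))\rho_im$ of these. By \ref{R1}, up to factors $1\pm O(\eps)$, an edge and a slot of $B_*$ now have the respective weights
\[2\sum_i\frac{d_ik^2m^{-1}\cdot2\eps\rho^{d_i-1}}{\rho_im}=\frac{2(d_0+d_1)k^2}{\rho m^2}\qquad\text{and}\qquad\sum_i\frac{k\rho^{d_i}}{\rho_im}=\frac k{\eps m}.\]
So each link $e\in B_*$ has weight $1+f(e)$ with $f(e)=O(\eps)$. The errors on the slots of each guest sum to $0$. By \eqref{eq:count}, the mean error $\bar f$ on the edges is $O_\eps(1/m)$.

We remove the errors by transferring weight between links $uz$ and $u'z$ of $B_*$. For a guest $s$, transfer $(f(us)-f(u's))/\deg_{B_*}(s)=O(1/m)$ from $us$ to $u's$. This removes all errors on slots.

For edges, consider the following random walk $T$ on the edges of $B_*$: choose a random end of the current edge, and then a random edge at that end. This walk is symmetric. In the graph formed by these edges, degrees are about $\rho m$ and codegrees are about $\rho^2m$. So three steps lead from any edge to any other with at least $1/20$ of the uniform probability. Hence $F=\sum_{j\ge0}T^j(f-\bar f)$ satisfies $F=O(\eps)$ and $F-TF=f-\bar f$. Transfer
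\[\frac{F(uw)-F(u'w)}{2\deg(w)}=O\Big(\frac{\eps}{\rho m}\Big)\]
from $uw$ to $u'w$, where $\deg(w)$ counts the edges of $B_*$ at $w$. This leaves error $\bar f$ on every edge.

For each pair $\{u,u'\}$, the transfers form a function on $N\cup\Sigma'$ that is $O(\eps^3\lambda)$. By Claim~\ref{cl:solve}, we can realise them by moving weight $y(S)=O(\eps/(\rho_i^2m^2))$ from $(S,u)$ to $(S,u')$ for each $S\in\cT_i$. This does not change the weights of stars or of links in $E_0$. A placement $(S,u)$ is affected by $O(\rho_im)$ vertices $u'$, so its weight changes by $O(\eps/(\rho_im))$. It therefore stays positive.
\end{proof}

Form a hypergraph on $\cS_*\cup B_*\cup E_0$ with an edge $\{S\}\cup(u\times S)$ for each placement. By \ref{S3}, its pair weights are $O_\eps(c/\log m)$. Multiply the weights by $1-3\eta/2$ and apply Lemma~\ref{lem:round}. This places most of $\cS_*$, so that each element is in at most $4\eta m$ unplaced stars of $\cS_*$ and at most $4\eta m$ unused links of $B_*\cup E_0$.

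\subsection{Covering down}

Place each star of $\bigcup_z\cD_z$ at its home. We finish in four steps.

\smallskip\noindent\emph{Step 1: edges inside $X$.}
Each vertex is in at most $4\eta m$ unused edges inside $X$. For each such edge $uv$, we place a star $S\in\cH_v$ with $u\times(S-v)\subseteq B_1$ at $u$. By \ref{R2}, Claim~\ref{cl:block} and Lemma~\ref{lem:select}, this can be done for all these edges at once.

\smallskip\noindent\emph{Step 2: slots at $X$, and the rest of $\cS_*$.}
Define the \emph{excess} of $v\in X$ to be
\[\#\{\text{unused edges at }v\}-\#\{\text{unplaced stars containing }v\}-d_0\,\#\{\text{unused slots at }v\},\]
where edges are counted in $R\cup J$. It is divisible by $d$, since this held initially and placing a star preserves it. By the choice of $|\cH_v|$, it equals $d\sigma_v/2\pm O(\eta m)$. There are $\sigma_v\pm O(\eta m)$ unused slots at $v$. So we can label these slots long or short in such a way that filling them accordingly makes the excess $0$.

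Make each such slot $vs$ a demand. Its options are the stars of $\cH_s$ of the prescribed size given by \ref{R3}. Also make each unplaced $S\in\cS_*$ a demand, with options the sets $u\times S\subseteq B_2$ for $u\in U$. Claim~\ref{cl:block} applies to the first kind with $\theta=2\theta_1$ and $\kappa=\theta_2^r$. Each demand of the second kind has at least $\theta_2^{r+1}m$ options, and each link lies in at most $8\eta m$ options of this kind. So Lemma~\ref{lem:select} lets us satisfy all the demands.

Now no slot at $X$ is unused. For $v\in X$, the unused edges at $v$ all go to $U$, and the unplaced stars containing $v$ all lie in $\cH_v$. As the excess is $0$, there are equally many of each.

\smallskip\noindent\emph{Step 3: the remaining edges at $X$.}
For each $z\in X$, pair the unused links $uz$ arbitrarily with the unplaced stars $S'\in\cH_z$. Each triple $(u,z,S')$ is a demand, whose options are the stars $S\in\cD_z$ given by \ref{R4}. An option occupies $S$, the links $u\times(S-z)$, and the links $h(S)\times(S'-z)$. These links are distinct, since $h(S)\notin S\cup\{u\}$. To carry out the option, move $S$ to $u$, and place $S'$ at $h(S)$ using the freed link $h(S)z$.

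Each element occurs in at most $\sqrt{\theta_2}\,m$ demands, and each demand has at least $\theta_3^2m$ options. Claim~\ref{cl:block} deals with the resources $S$ and $u\times(S-z)$. The stars of $\cD_z$ have distinct homes, so a given link lies in $h(S)\times(S'-z)$ for at most $2\sqrt{\theta_2}\,m$ options in total. Since $\theta_2\ll\theta_3$, Lemma~\ref{lem:select} applies. Afterwards every link meeting $X$ is used.

\smallskip\noindent\emph{Step 4: the remaining slots.}
Each guest $s$ has as many unused slots as unplaced stars. The slots are at $U$, and the stars lie in $\cH_s$. Repeat Step 3 for $z\in\Sigma$, using $\cD_s$ and $B_6$, which are still untouched. Step 3 freed at most $\sqrt{\theta_3}\,m$ slots at each vertex, so each element occurs in at most $\sqrt{\theta_4}\,m$ demands. Each demand has at least $\theta_5^2m$ options, and $\theta_4\ll\theta_5$. So Lemma~\ref{lem:select} applies again.

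All stars are now placed and all slots are used. The graph $J'$ of unused edges lies inside $U$. Its edges were left by the rounding or lie in $B_2\cup B_4\cup B_6\cup P$. Hence $\Delta(J')=O(\theta_6m)\le\gamma'm$, which proves \ref{L3}.\qed

\section{Concluding remarks}\label{sec:concl}

We have not determined the best constant $K$. For guests with many bare paths, \cite{ABCHPT} needs only $(1+\delta)n$ suitably distributed odd vertices to correct parities. Theorem~\ref{thm:main} does not recover this sharper count, and so does not imply the tree packing theorem of that paper.

Theorem~\ref{thm:main} also says nothing about almost regular guests, which \ref{I1} excludes. There the degrees of the host must be matched much more closely. The conjecture of Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO} on decomposing $K_n$ into spanning regular graphs of bounded degree belongs to this range.

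\end{document}
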